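\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\tU}{\widetilde U}
\newcommand{\db}{\overline\partial}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eu}{\mathrm{eu}}

\begin{document}

\title[Flat circle bundles on quasi-projective varieties]{Flat circle bundles on quasi-projective varieties and their secondary classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

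\begin{abstract}
We prove nonlinear versions of the theorems of Corlette--Simpson and of Reznikov, on a smooth quasi-projective variety and with no condition at infinity. A $C^2$ action of the fundamental group on the circle without finite orbit is either conjugate to a finite cover of a projective action or, up to a finite cyclic group, pulled back from an orbicurve. For $C^\infty$ actions without finite orbit which do not virtually come from a curve, the Godbillon--Vey class is $\pi^2$ times a rational class. The proof extends the Euler class to a compactification and shows that the extension cannot have positive square.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A flat complex vector bundle has secondary classes $\widehat c_p$ of degree $2p-1$ with coefficients in $\C/\Z$ \cite{CS}. Reznikov \cite{Re1} proved that on a smooth projective variety they are torsion for $p\geq2$, and he treated open varieties in \cite[\S 6.1]{Re2}. Iyer and Simpson extended the classes over the boundary when the monodromy at infinity is unipotent. They showed that the extensions are torsion, first for a smooth boundary divisor \cite{IS1} and recently for normal crossings \cite{IS2}.

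In rank two the flat bundles themselves are classified. By Corlette--Simpson \cite{CoS} and Loray--Pereira--Touzet \cite{LPT}, a Zariski dense representation of a quasi-projective fundamental group in $\mathrm{SL}_2(\C)$ factors projectively through an orbicurve or a polydisc Shimura variety.

For monodromy in $\mathrm{SL}_2(\R)$, the class $\widehat c_2$ is essentially the Godbillon--Vey class of the associated flat circle bundle \cite{BG}. The latter class is defined for every flat circle bundle with $C^2$ monodromy. Over curves it takes arbitrary real values \cite{Th1}.

\begin{question}
Which flat circle bundles exist on a smooth algebraic variety? Are their Godbillon--Vey classes rational when they do not come from curves?
\end{question}

The linear proofs use an algebraic variety of representations, Galois conjugation and harmonic metrics, and these are not available for a diffeomorphism group. Nevertheless the linear classification persists. Write $\PSL_2^{(k)}(\R)$ for the group of lifts of the elements of $\PSL_2(\R)$ to the connected $k$-fold cover of $\mathbb P^1(\R)$.

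\begin{theorem}\label{main}
Let $U$ be a smooth connected complex quasi-projective variety, let $\Gamma=\pi_1(U)$, and let $\rho:\Gamma\to\Diff^2_+(S^1)$ be an action without finite orbit. Then one of the following holds.
\begin{enumerate}
\item $\rho$ is topologically conjugate to an action by rotations.
\item $\rho$ is topologically conjugate to a representation with dense image in some $\PSL_2^{(k)}(\R)$.
\item There are a surjective morphism $q:U\to Y$ to a hyperbolic orbicurve and a finite cyclic central subgroup $Z\subset\rho(\Gamma)$ such that $\Gamma\to\rho(\Gamma)/Z$ factors through $q_*:\Gamma\to\pi_1^{\rm orb}(Y)$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the monodromy at infinity. The conclusion concerns the action itself, even when it has an exceptional minimal set.

Say that $\rho$ \emph{virtually comes from a curve} if on some finite \'etale cover of $U$ it factors, modulo a finite central subgroup, through a morphism to an orbicurve.

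\begin{corollary}\label{gv}
Let $\rho:\Gamma\to\Diff_+^\infty(S^1)$ have no finite orbit, and suppose that it does not virtually come from a curve. Let $M\to U$ be the associated flat circle bundle. Then the Godbillon--Vey class of $M$ lies in $\pi^2H^3(M,\Q)$.
\end{corollary}

\begin{corollary}\label{groups}
Suppose that $\Gamma=\pi_1(U)$ has no Zariski dense representation in $\PSL_2(\R)$. Then every homomorphism $\Gamma\to\Diff^2_+(S^1)$ has a finite orbit or is conjugate to an action by rotations. If moreover all subgroups of finite index in $\Gamma$ have finite abelianization, every such homomorphism has finite image.
\end{corollary}

Some smoothness is necessary. A torsion-free subgroup of finite index in the mapping class group of a pointed surface of genus at least two is a quasi-projective group. Nielsen's action of this group on the circle is faithful and minimal, and is conjugate to a bi-Lipschitz action \cite{DKN}. The group contains $\Z^2$, and powers of Dehn twists have infinitely many fixed points, so none of (1)--(3) holds. We do not settle the regularities between Lipschitz and $C^2$, and we do not classify actions with a finite orbit.

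The proof has three main constructions. Write $U=X-D$, with $X$ smooth projective and $D$ a simple normal crossings divisor.

First we extend the real Euler class to a class $\eu(\rho/X)\in H^2(X,\R)$. We patch together measures invariant under the local monodromy groups, following the way connections are patched in \cite{IS1}. Over curves there is a related invariant in bounded cohomology \cite{BIW}.

Next we compute this class from a harmonic measure in the sense of Garnett \cite{Ga}. Over surfaces this idea is due to Frankel and Thurston, and is developed in \cite{AMN}. We prove a Bochner formula, in the spirit of Siu \cite{Si} and Sampson \cite{Sa}, valid for actions by homeomorphisms. It shows that the $(1,1)$ part of $\eu(\rho/X)$ has nonnegative square, and that the harmonic measure is pluriharmonic if the square vanishes.

Finally we use differentiability, through a one-sided variant of the Liouville cocycle of Navas \cite{Na1}; see also \cite{Re2}. It gives a pluriharmonic map to a Hilbert space, as in \cite{KS} for compact manifolds. The main difficulty is that this map need not have finite energy near $D$. We show that for $C^2$ monodromy its energy up to distance $R$ is $o(R^2)$, which is just enough for the integrations by parts. An argument related to K\"ahler hyperbolicity \cite{Gr} then forces the square of the Euler class to vanish.

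The two pluriharmonic objects turn out to define the same holomorphic foliation. The theorem follows from the action of $\Gamma$ on its leaf space, by a dichotomy of the kind used in \cite{DP}. For standard facts on rotation numbers and for Denjoy's theorem we refer to \cite{Na2}.

\section{A complete metric on $U$}

Until the last section $n=\dim U\geq2$. Let $\tU$ be the universal cover, and identify $S^1=\R/\Z$. We identify $\Gamma$-invariant forms on $\tU$ with forms on $U$. Put $d^c=\frac i2(\db-\partial)$, so that $dd^c=i\partial\db$. The letters $c,C$ denote positive constants.

Let $D_i$ be the components of $D$. Choose a hermitian metric on $\mathcal O(D_i)$ such that $\ell_i=-\log\|1_{D_i}\|^2\geq1$. The form $dd^c\ell_i$ extends smoothly to $X$ and represents $2\pi[D_i]$. Given a K\"ahler form $\omega_0$ on $X$ and a small $\varepsilon>0$, put
\begin{equation}\label{metric}
\omega=\omega_0-\varepsilon\sum_i dd^c\log\ell_i
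\ \geq\ (1-C\varepsilon)\omega_0+\varepsilon\sum_i\frac{d\ell_i\wedge d^c\ell_i}{\ell_i^2}.
\end{equation}
This is a complete K\"ahler metric of finite volume. Near a point of $D$ it is quasi-isometric to the product Poincar\'e metric on $(\Delta^*)^l\times\Delta^{n-l}$. All norms refer to $\omega$. Smooth forms on $X$ are bounded, and so are the $d\log\ell_i$. In particular $\omega-\omega_0$ has a bounded primitive.

The metric has bounded geometry in quasi-coordinates \cite{Kb}. Harnack's inequality and interior estimates therefore give
\begin{equation}\label{harnack}
|\nabla^ju|\leq C_ju
\end{equation}
for every nonnegative harmonic function $u$ on $\tU$.

The function $r=\log(1+\sum\ell_i)$ is proper on $U$ and has bounded gradient. Choose cutoffs $\chi_R$ equal to $1$ on $\{r\leq R\}$, supported in $\{r\leq2R\}$, with $|d\chi_R|\leq C/R$. They show that
\begin{equation}\label{stokes}
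\int_Ud\Phi=0\quad\text{if $\Phi$ is bounded and $d\Phi$ is integrable.}
\end{equation}

We will use the pointwise Hodge--Riemann relations. If $K$ is a purely imaginary primitive $(1,1)$-form and $\sigma$ is a $(2,0)$-form, then
\begin{equation}\label{HR}
K^2\wedge\omega^{n-2}=c|K|^2\omega^n,\qquad
\sigma\wedge\bar\sigma\wedge\omega^{n-2}=c'|\sigma|^2\omega^n,\qquad c,c'>0 .
\end{equation}

\begin{lemma}\label{gap}
Let $\cH$ be an orthogonal representation of $\Gamma$ on a Hilbert space, without almost invariant vectors. Every compactly supported $W^{1,2}$ section $\varphi$ of the associated flat bundle satisfies
$\|\varphi\|_{L^2(U)}\leq C\|d\varphi\|_{L^2(U)}$.
\end{lemma}

\begin{proof}
By \eqref{metric}, the eigenvalues of $\omega_0$ with respect to $\omega$ are at most $(1-C\varepsilon)^{-1}$, and the smallest tends to zero at $D$. For small $\varepsilon$, the trace of $\omega-\omega_0$ is thus at least $1/2$ outside a compact set $U_0$. This trace is the divergence of a bounded vector field. Multiplying by $|\varphi|^2$ and integrating by parts gives
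\[
\int_U|\varphi|^2\leq C\int_U|\varphi||d\varphi|+C\int_{U_0}|\varphi|^2 .
\]

It remains to bound the last term. Choose a connected, relatively compact smooth domain $V\subset\tU$ whose image contains $U_0$, and which contains a ball and its translates by a finite generating set of $\Gamma$. Let $v$ be the mean of $\varphi$ on $V$. The Poincar\'e inequality gives $\|\varphi-v\|_{L^2(V)}\leq C\|d\varphi\|_{L^2(U)}$. Comparing the ball with its translates, we find $|\gamma v-v|\leq C\|d\varphi\|_{L^2(U)}$ for each generator $\gamma$. As there are no almost invariant vectors, $|v|$ satisfies a bound of the same form.
\end{proof}

\section{Patched measures and the extended Euler class}

In this section and the next, $\rho$ may be any action by orientation preserving homeomorphisms.

Let $\mathrm{or}(o,s,t)$ be $1$ or $-1$ according to the cyclic order of three points of $S^1$, and $0$ if two of them coincide. For signed measures $\lambda,\lambda'$ of total mass zero, put
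\[
\Omega(\lambda,\lambda')=\frac12\iint\mathrm{or}(o,s,t)\,\lambda(ds)\,\lambda'(dt).
\]
The cocycle identity for $\mathrm{or}$ shows that this does not depend on $o$. Thus $\Omega$ is a skew form, invariant under $\Homeo_+(S^1)$ and bounded for the total variation norm.

An \emph{equivariant family} is a map $x\mapsto\mu_x$ from $\tU$ to probability measures on $S^1$, smooth for that norm, with $\mu_{\gamma x}=\rho(\gamma)_*\mu_x$. Extend $\Omega$ to measure-valued forms by the wedge product. Then
\[
e(\mu)=\Omega(d\mu,d\mu)
\]
is a closed $2$-form on $U$. For two families,
\begin{equation}\label{transgression}
e(\mu)-e(\mu')=d\,\Omega(\mu-\mu',\,d\mu+d\mu').
\end{equation}
Up to sign, $e(\mu)$ represents the real Euler class on $U$; we will not need this.

Call a family \emph{patched} if it has the form $\mu^\#=\sum\zeta_j\mu_j$, where $(\zeta_j)$ is a smooth partition of unity subordinate to a finite open cover $(V_j)$ of $X$, and $\mu_j$ is a locally constant equivariant family over $V_j\cap U$.

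\begin{proposition}\label{patched}
Patched families exist. The form $e(\mu^\#)$ extends smoothly to $X$, and its class
\[
\eu(\rho/X)\in H^2(X,\R)
\]
is independent of the choices. It is compatible with pullback by morphisms $X'\to X$ sending $X'-D'$ into $X-D$.
\end{proposition}

\begin{proof}
Take for the $V_j$ coordinate polydiscs adapted to $D$. The group $\pi_1(V_j\cap U)$ is abelian, so it preserves a probability measure on $S^1$. This gives $\mu_j$.

Now take any patched family and a point $y\in X$. Let $V$ be a small ball about $y$. Only the indices $j$ with $y\in\operatorname{supp}\zeta_j$ matter on $V$; fix one of them, $j_0$. Over $V\cap U$ we have $d\mu^\#=\sum(\mu_j-\mu_{j_0})d\zeta_j$, hence
\[
e(\mu^\#)=\sum_{j,j'}\Omega(\mu_j-\mu_{j_0},\mu_{j'}-\mu_{j_0})\,d\zeta_j\wedge d\zeta_{j'} .
\]
The coefficients are locally constant functions on the connected set $V\cap U$, so the form extends. For the same reason, the primitive in \eqref{transgression} extends when both families are patched. Finally, the pullback of a patched family is patched.
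\end{proof}

Write the Hodge decomposition as
\[
\eu(\rho/X)=[\theta]+a+[\bar\theta],
\]
where $\theta$ is a holomorphic $2$-form on $X$ and $a\in H^{1,1}(X,\R)$.

\section{A Bochner formula for harmonic measures}

Until the last section we assume
\begin{equation}\tag{$*$}
\rho(\Gamma)\text{ preserves no probability measure on }S^1 .
\end{equation}

\begin{lemma}\label{harmonic}
There is an equivariant family $\nu$ such that $x\mapsto\nu_x(B)$ is harmonic for every Borel set $B$. It is nonconstant, the measures $\nu_x$ are mutually equivalent and have no atoms, and $|\nabla^j\nu|\leq C_j\nu$.
\end{lemma}

\begin{proof}
The measurable equivariant maps from $\tU$ to probability measures form a nonempty, convex, weak-$*$ compact subset of the dual of $L^1(\tU,C(S^1))$. The heat semigroup of $\tU$ preserves constants, since the curvature is bounded. It therefore acts on this set by commuting continuous affine maps, and has a fixed point by the Markov--Kakutani theorem. After applying the heat kernel once, the fixed point is defined everywhere and each $\nu_x(B)$ is harmonic.

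Applying \eqref{harnack} to all the $\nu_x(B)$ gives the estimates and the equivalence of the measures. It also shows that the density of $\nu_x$ with respect to $m=\nu_{x_0}$ is a smooth function of $x$ with values in $L^\infty(m)$. The family is nonconstant by $(*)$.

The function $\sum_t\nu_x(\{t\})^2$ descends to $U$ and has bounded derivatives. Its Laplacian is $2\sum_t|d\nu_x(\{t\})|^2$, which vanishes by \eqref{stokes}. So the atomic part of $\nu_x$ is independent of $x$, hence invariant, hence zero.
\end{proof}

Lift the measures periodically to $\R$, and put
\[
H(x,t)=\int_0^t\nu_x,\qquad \langle\,\cdot\,\rangle=\int_{S^1}(\,\cdot\,)\,\nu_x .
\]
The operators $d,\partial,\db$ always act on $x$ alone. A prime denotes the derivative in $t$ with respect to $m$, so that $\nu=H'm$. Since $m$ has no atoms, Leibniz' rule holds for this derivative. Define
\[
\alpha=\partial H-\langle\partial H\rangle,\qquad
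K=\partial\db H-\langle\partial\db H\rangle .
\]
These forms are periodic in $t$, bounded, and of mean zero. Changing the origin of the circle adds a function of $x$ to $H$, so $\alpha$ and $K$ are equivariant. The form $K$ is purely imaginary, and it is primitive because $H$ is harmonic. We have
\[
\partial\nu=\alpha'm,\qquad\db\nu=\bar\alpha'm,\qquad\partial\db\nu=K'm.
\]

On $U$ we get bounded forms
\[
\sigma=\int_{S^1}\alpha\wedge\partial\nu,\qquad E=\int_{S^1}\alpha\wedge\db\nu .
\]
Here $\alpha$ may be replaced by $\partial H$, as $d\nu$ has total mass zero. Integration by parts in $t$ shows that $E$ is real. For $0<t<1$ we have $dH(t)=\frac12\int\mathrm{or}(0,s,t)\,(d\nu)(ds)$, so
\[
e(\nu)=\int_{S^1}dH\wedge d\nu=\sigma+2E+\bar\sigma .
\]
Differentiating the definition of $\alpha$ gives
\begin{equation}\label{structure}
\partial\alpha=\sigma,\qquad\db\alpha=E-K,\qquad
\partial\bar\alpha=E+K,\qquad\db\bar\alpha=\bar\sigma .
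\end{equation}
In particular the bounded equivariant form $\beta=\alpha+\bar\alpha$ satisfies
\begin{equation}\label{primitive}
d\beta(\,\cdot\,,t)=e(\nu)\quad\text{for every }t\in S^1 .
\end{equation}

\begin{proposition}\label{bochner}
We have
\[
\int_Ue(\nu)^2\wedge\omega^{n-2}
=\int_U\bigl(12\langle K^2\rangle+6\,\sigma\wedge\bar\sigma\bigr)\wedge\omega^{n-2}.
\]
\end{proposition}

\begin{proof}
Put
\[
T=\int_{S^1}\partial\nu\wedge\bar\alpha\wedge K,
\quad\text{so that}\quad
\bar T=\int_{S^1}\alpha\wedge\db\nu\wedge K .
\]
By \eqref{structure}, $\partial K=-\partial E$ is independent of $t$. Since $\langle K\rangle=0$ and $\langle\bar\alpha\rangle=0$, we find
\begin{equation}\label{first}
\partial\langle\bar\alpha\wedge K\rangle=T+\langle K^2\rangle .
\end{equation}
Integration by parts in $t$ gives $\int_{S^1}\alpha\wedge\bar\alpha\wedge\partial\db\nu=-T-\bar T$. Hence
\begin{equation}\label{second}
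\partial\int_{S^1}\alpha\wedge\bar\alpha\wedge\db\nu
=\sigma\wedge\bar\sigma-(E^2+\bar T)-(T+\bar T).
\end{equation}
The left sides of \eqref{first} and \eqref{second} are $\partial$ of bounded $(1,2)$-forms on $U$. By \eqref{stokes}, their integrals against $\omega^{n-2}$ vanish. Thus $T$, $\bar T$ and $-\langle K^2\rangle$ have the same integral, and
\[
\int_UE^2\wedge\omega^{n-2}
=\int_U\bigl(3\langle K^2\rangle+\sigma\wedge\bar\sigma\bigr)\wedge\omega^{n-2}.
\]
The $(2,2)$ part of $e(\nu)^2$ is $4E^2+2\sigma\wedge\bar\sigma$, and the formula follows.
\end{proof}

\begin{corollary}\label{equality}
We have $a^2\cdot[\omega_0]^{n-2}\geq0$. If equality holds, $\nu$ is pluriharmonic.
\end{corollary}

\begin{proof}
Both $e(\nu)-e(\mu^\#)$ and $\omega-\omega_0$ are bounded and have bounded primitives. By \eqref{stokes} we may use $e(\nu)$ and $\omega$ to compute cup products on $X$. For $(2,0)$-forms write $\|\sigma\|^2=\int_U\sigma\wedge\bar\sigma\wedge\omega^{n-2}$. Pairing with $\bar\theta$ gives
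\[
\int_U\sigma\wedge\bar\theta\wedge\omega^{n-2}=\|\theta\|^2,
\]
so $\|\theta\|\leq\|\sigma\|$. The left side in Proposition \ref{bochner} equals $a^2\cdot[\omega_0]^{n-2}+2\|\theta\|^2$. Therefore
\[
a^2\cdot[\omega_0]^{n-2}\geq12\int_U\langle K^2\rangle\wedge\omega^{n-2}+4\|\sigma\|^2 .
\]
By \eqref{HR} the right side is nonnegative. If it vanishes then $K=0$ on the support of $m$, so $\partial\db\nu=K'm=0$.
\end{proof}

\section{The Liouville cocycle and its pluriharmonic map}

From now on $\rho$ takes values in $\Diff^2_+(S^1)$.

\subsection{The cocycle}

Let $\A=\{(s,t)\in S^1\times S^1:s\neq t\}$. Regard $I=(s,t)$ as the positively oriented arc from $s$ to $t$, of length $|I|\in(0,1)$. Diffeomorphisms act on functions on $\A$ as on half-densities:
\[
(g^{-1}v)(s,t)=v(gs,gt)\sqrt{g'(s)g'(t)} .
\]
This action is orthogonal on the real Hilbert space $\cH=L^2(\A,ds\,dt)$. Fix $0<\delta<1/2$, and put
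\[
L(I)=|I|^{-1}\ \text{ if }|I|<\delta,\qquad L(I)=0\ \text{ otherwise}.
\]
Changing $\delta$ changes $L$ by an element of $\cH$.

\begin{lemma}\label{cocycle}
Let $g\in\Diff^2_+(S^1)$.
\begin{enumerate}
\item We have $gL-L\in\cH$. Thus $\Diff^2_+(S^1)$ acts isometrically on the affine space $L+\cH$.
\item We have $\|g^NL-L\|^2=o(N\log N)$ as $N\to\infty$.
\item A subgroup with a bounded orbit in $L+\cH$ is topologically conjugate to a group of rotations.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $h=|I|\to0$. Since $g''$ is uniformly continuous,
\[
|gI|=\tfrac h2\bigl(g'(s)+g'(t)\bigr)+o(h^2)=h\sqrt{g'(s)g'(t)}+o(h^2)
\]
uniformly in $s$. So $g^{-1}L-L$ tends to zero uniformly as $|I|\to0$. Away from short arcs both terms are bounded. Hence $g^{-1}L-L$ is bounded on $\A$.

(2) Put $L_j=g^{-j}L$, and define
\[
v=|L_1-L_0|\,\mathbf 1_{|I|<1/N},\qquad w=|L_1^2-L_0^2|\,\mathbf 1_{|I|\geq1/N}.
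\]
By the proof of (1), $\|v\|_{L^2}^2=o(1/N)$ and $\|w\|_{L^1}=o(\log N)$. Transport $v$ as a half-density and $w$ as a density by $g^{-j}$, to get $v_j$ and $w_j$ of the same norms. At each point of $\A$ and for each $j$, either $|L_{j+1}-L_j|\leq v_j$ or $|L_{j+1}^2-L_j^2|\leq w_j$. For nonnegative numbers one has
\[
(A+\sqrt B)^2+w\leq(A+\sqrt{B+w})^2.
\]
Induction, applied to the sequence $L_0,\dots,L_N$ and to its reverse, gives
\[
|L_N-L_0|\leq\sum_{j<N}v_j+\Bigl(\sum_{j<N}w_j\Bigr)^{1/2}.
\]
Thus $\|L_N-L_0\|^2\leq2N^2\|v\|_{L^2}^2+2N\|w\|_{L^1}=o(N\log N)$.

(3) An equicontinuous group has compact closure in $\Homeo_+(S^1)$, and so is conjugate to a group of rotations. If the subgroup is not equicontinuous then, after decreasing $\delta$, there are arcs $J$ as short as we like and elements $g$ with $|gJ|\geq\delta$. On arcs containing $J$ the function $g^{-1}L$ vanishes. Hence
\[
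\|g^{-1}L-L\|^2\geq\int_{|J|}^\delta\frac{h-|J|}{h^2}\,dh,
\]
which tends to infinity as $|J|\to0$.
\end{proof}

By $(*)$ and part (3), $\Gamma$ has no fixed point in $L+\cH$. It also has no almost invariant unit vectors $v$ in $\cH$. Otherwise the images of the measures $v^2ds\,dt$ under $(s,t)\mapsto s$ would accumulate at an invariant probability measure. So Lemma \ref{gap} applies to $\cH$.

\subsection{A model near the boundary}

\begin{lemma}\label{model}
There is a smooth equivariant map $f_0:\tU\to L+\cH$ with
\[
\int_{r\leq R}|df_0|^2=o(R^2).
\]
\end{lemma}

\begin{proof}
Cover $X$ by finitely many polydiscs $V$ with $V\cap U=(\Delta^*)^l\times\Delta^{n-l}$. On the universal cover of $V\cap U$, write the first $l$ coordinates as $\exp(2\pi i(x_j+iy_j))$ with $y_j>1$. Let $\gamma_1,\dots,\gamma_l\in\Gamma$ be the corresponding commuting deck transformations. By Lemma \ref{cocycle}(2) there is a nondecreasing function $b\geq1$, with $b(y)^2=o(y\log y)$, such that
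\[
\|\gamma_j^NL-L\|\leq b(y)\quad\text{for }|N|\leq y
\]
in all the charts.

Choose a smooth $\phi\geq0$ of integral one, supported in $[-1,1]$, and put $\phi_y(x)=\int_{x/y}^{(x+1)/y}\phi$. Then $\sum_{N\in\Z}\phi_y(x-N)=1$. Only terms with $|x-N|\leq y+1$ occur, and their first derivatives in $x$ and $y$ are $O(y^{-2})$. Define
\[
f_V=\sum_{N_1,\dots,N_l}\ \prod_{j=1}^l\phi_{y_j}(x_j-N_j)\ \gamma_1^{N_1}\cdots\gamma_l^{N_l}L .
\]
This gives an equivariant map over $V\cap U$.

Differentiate in $x_j$ or $y_j$, and fix the indices other than $N_j$. The differentiated coefficients have sum zero, and the sum of their absolute values is $O(1/y_j)$. The points they multiply lie within $b(4y_j)$ of each other. Since $y_j\partial_{x_j}$ and $y_j\partial_{y_j}$ have length comparable to one, $|df_V|\leq C\sum_jb(4y_j)$ over any compact subset of $V$.

Consider a small neighbourhood of a point of $V\cap V'$, and fix a lift. For the branches of $D$ through that point, the logarithmic coordinates of the two charts differ by bounded functions, and the meridians agree. For the other branches the logarithmic coordinates are bounded. Hence $f_V$ and $f_{V'}$ both lie within $C+C\sum b(Cy_j)$ of the point $\prod\gamma_j^{\lfloor x_j\rfloor}L$, where $j$ runs over the branches through the point.

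Glue the $f_V$ by a smooth partition of unity on $X$. By compactness the resulting map satisfies $|df_0|\leq C+C\sum_ib(C\ell_i)$. The volume element of a punctured factor is $dx\,dy/y^2$, so
\[
\int_{r\leq R}|df_0|^2\leq C+C\int_1^{Ce^R}b(Cy)^2\,\frac{dy}{y^2}=o(R^2).\qedhere
\]
\end{proof}

\subsection{The pluriharmonic map}

\begin{proposition}\label{section}
There is a nonconstant equivariant pluriharmonic map $f:\tU\to L+\cH$ with
\begin{equation}\label{growth}
\int_{r\leq R}|df|^2=o(R^2).
\end{equation}
\end{proposition}

\begin{proof}
Exhaust $U$ by relatively compact open sets $U_j$. Let $\varphi_j\in W^{1,2}_0(U_j)$ minimize the energy of $f_0+\varphi_j$ on $U_j$; it exists by Lemma \ref{gap}. Let $w>0$ be a Lipschitz function with $|dw|\leq\kappa w$. Testing the Euler--Lagrange equation against $w^2\varphi_j$, and applying Lemma \ref{gap} to $w\varphi_j$, we get
\begin{align*}
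\|w\,d\varphi_j\|^2&\leq\|w\,df_0\|\bigl(\|w\,d\varphi_j\|+2\kappa\|w\varphi_j\|\bigr)
+2\kappa\|w\,d\varphi_j\|\,\|w\varphi_j\|,\\
\|w\varphi_j\|&\leq C\|w\,d\varphi_j\|+C\kappa\|w\varphi_j\| .
\end{align*}
For a fixed small $\kappa$ these imply
\[
\|w\varphi_j\|+\|w\,d\varphi_j\|\leq C\|w\,df_0\|,
\]
with $C$ independent of $j$ and $w$.

Take $w=\exp(-\kappa'\max(r-R,0))$, with $\kappa'$ small and independent of $R$. By Lemma \ref{model}, $\|w\,df_0\|^2$ is finite and is $o(R^2)$. A subsequence of the $f_0+\varphi_j$ therefore converges weakly in $W^{1,2}_{\rm loc}$ to a harmonic, hence smooth, equivariant map $f$. It satisfies \eqref{growth} by lower semicontinuity. It is nonconstant because $\Gamma$ has no fixed point.

Extend the scalar product of $\cH$ complex bilinearly to forms. Since $f$ is harmonic, \eqref{HR} gives
\[
d\bigl((\db f,\partial\db f)\wedge\omega^{n-2}\bigr)=c|\partial\db f|^2\omega^n .
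\]
Multiply by $\chi_R^2$, integrate by parts and apply Cauchy--Schwarz. This yields
\[
\int\chi_R^2|\partial\db f|^2\leq CR^{-2}\int_{r\leq2R}|df|^2,
\]
which tends to zero.
\end{proof}

We attach to $f$ the form
\[
\widetilde\Theta=df\wedge d^cf,
\]
where the product is taken pointwise on $\A$. It is a smooth, closed, semipositive $(1,1)$-form on $\tU$ with values in $L^1(\A)$, and it is equivariant as a density on $\A$. Its integral $\Theta=\int_\A\widetilde\Theta$ is a closed semipositive form on $U$, with $\Theta\wedge\omega^{n-1}=c|df|^2\omega^n$.

\section{The square of the Euler class}

\begin{proposition}\label{surface}
If $X$ is a surface, then $a^2\leq0$.
\end{proposition}

\begin{proof}
Suppose $a^2>0$, and choose the sign so that $\pm a$ has positive degree. On a compact K\"ahler surface, a real $(1,1)$-class of positive square and positive degree is pseudo-effective. A pseudo-effective class is the sum of a nef class and an effective $\R$-divisor \cite[\S4]{Bo}. Apply this to $\pm a$ minus a small K\"ahler class. We find that $\pm a$ is the sum of a K\"ahler class and an effective $\R$-divisor.

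Such a decomposition persists under blowing up points. Blow up until the union of this divisor and $D$ has simple normal crossings, and remove all these curves, including the exceptional ones, from $U$. The new fundamental group surjects onto $\Gamma$, so $(*)$ still holds, and the class $a$ pulls back by Proposition \ref{patched}. After a small change of the K\"ahler class, we may thus assume
\[
\pm a=[\omega_0]+\sum a_i[D_i],\qquad a_i>0\text{ for all }i.
\]
Carry out the preceding constructions on this pair, with this K\"ahler form $\omega_0$.

Pair $\beta(\,\cdot\,,s)$ with $\widetilde\Theta$ through the initial point $s$ of an arc. The result is a form on $U$, and by \eqref{primitive}
\[
e(\nu)\wedge\Theta=d\int_\A\beta\wedge\widetilde\Theta .
\]
Put $\psi=1+\frac1{2\pi}\sum a_i\ell_i$. The form $\omega_0+dd^c\psi$ extends smoothly to $X$ and represents $\pm a$. So $\omega+dd^c\psi$ differs from $\pm(e(\nu)-\theta-\bar\theta)$ by the differential of a bounded form. Moreover $(\theta+\bar\theta)\wedge\Theta=0$ by type. Hence
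\[
(\omega+dd^c\psi)\wedge\Theta=d\Phi,\qquad|\Phi|\leq C|df|^2 .
\]

Let $\chi=F(\psi)$, with $F$ Lipschitz, nonincreasing and eventually zero. Then
\[
\int_U\chi\,dd^c\psi\wedge\Theta=-\int_UF'(\psi)\,d\psi\wedge d^c\psi\wedge\Theta\geq0 .
\]
It follows that $\int\chi|df|^2\leq C\int|d\chi||df|^2$. Take $\chi=\max(\psi^{-\kappa}-\eta,0)$ and let $\eta\to0$. Since $d\log\psi$ is bounded,
\[
\int_U\psi^{-\kappa}|df|^2\leq C\kappa\int_U\psi^{-\kappa}|df|^2,
\]
with $C$ independent of $\kappa>0$. The integral is finite by \eqref{growth}, because $\psi$ is comparable to $e^r$. For small $\kappa$ we get $df=0$, a contradiction.
\end{proof}

From now on take $[\omega_0]$ to be a very ample class.

\begin{theorem}\label{pluri}
The family $\nu$ is pluriharmonic.
\end{theorem}

\begin{proof}
Let $S\subset X$ be a general linear section of dimension two. It meets $D$ in a simple normal crossings divisor, and $\pi_1(S\cap U)\to\Gamma$ is onto \cite{GM}. Propositions \ref{patched} and \ref{surface} give $a^2\cdot[\omega_0]^{n-2}=(a|_S)^2\leq0$. Apply Corollary \ref{equality}.
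\end{proof}

\section{The holomorphic foliation and its leaf space}

The next lemma adapts the argument by which symmetric stationary measures on an interval are shown to be invariant \cite{DKN}.

\begin{lemma}\label{wedge}
For all $v\in\cH$ and all Borel sets $B\subset S^1$,
\[
\partial(f-L,v)\wedge\partial\nu(B)=0 .
\]
\end{lemma}

\begin{proof}
For $s\leq t\leq s+1$ put $u(x,s,t)=\nu_x([s,t])$. Define equivariant forms depending on $s\in S^1$ by
\[
W=\int_s^{s+1}u\,d^cu\ \nu(dt),\qquad Q=\int_s^{s+1}du\wedge d^cu\ \nu(dt).
\]
By Theorem \ref{pluri}, $dd^cu=0$, so $dW=Q+\int u\,du'\wedge d^cu\ m(dt)$. The $(1,1)$ part of $du'\wedge d^cu$ is $\frac12(du\wedge d^cu)'$, and $du$ vanishes at both endpoints. Integration by parts in $t$ gives
\[
(dW)^{1,1}=\tfrac12Q .
\]
Define a smooth function $P$ on $U$ by $P\omega^n=\int_\A Q\wedge\widetilde\Theta\wedge\omega^{n-2}$. By \eqref{HR},
\[
P=c\int_\A\int|\partial u\wedge\partial f|^2\,\nu(dt)\geq0,
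\qquad
\tfrac12P\omega^n=d\int_\A W\wedge\widetilde\Theta\wedge\omega^{n-2}.
\]
Multiply the second identity by $\chi_R^2$ and integrate by parts. Apply Cauchy--Schwarz for the semipositive pairing on $1$-forms defined by $\widetilde\Theta\wedge\omega^{n-2}$, using $0\leq u\leq1$. We obtain
\[
\int\chi_R^2P\leq C\Bigl(\int\chi_R^2P\Bigr)^{1/2}\Bigl(\int|d\chi_R|^2|df|^2\Bigr)^{1/2}.
\]
By \eqref{growth}, $P=0$.

Fix $x$. For almost every arc $I$, with initial point $s$, we thus have $\partial f(x)(I)\wedge\partial u(x,s,t)=0$ for $m$-almost every $t$. This holds for every $t$, since $\partial u$ is continuous in $t$ and constant on the gaps of the support of $m$. The arcs $[s,t]$ determine a measure, so $\partial f(x)(I)\wedge\partial\nu_x=0$.
\end{proof}

Both $f$ and $\nu$ are nonconstant. Hence all the holomorphic $1$-forms $\partial(f-L,v)$ and $\partial\nu(B)$ are pointwise proportional. Let $\cF$ be the algebra of holomorphic functions $h$ on $\tU$ such that $dh\wedge\partial\nu(B)=0$ for all $B$. It is stable under $\Gamma$. Since $\tU$ is simply connected, the functions $(f-L,v)$ and $\nu(B)$ are real parts of elements of $\cF$.

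\begin{lemma}\label{leaves}
There are a Riemann surface $\Sigma$, an action of $\Gamma$ on $\Sigma$ by automorphisms, and an equivariant holomorphic surjection $p:\tU\to\Sigma$ through which every element of $\cF$ factors.
\end{lemma}

\begin{proof}
Fix a nonconstant $h_0\in\cF$. At a point $x$ write $h_0-h_0(x)=z^d$, where the germ $z$ is not a proper power. By the factorization theorem of Mattei and Moussu \cite{MM}, every holomorphic germ $h$ with $dh\wedge dz=0$ is a convergent series in $z$. Let $j$ be the greatest common divisor of the exponents occurring in the series of the elements of $\cF$, and put $w=z^j$.

Each $h\in\cF$ is now a series $h^x(w)$. These series converge on a common disc, as one sees by restricting to a disc through $x$ on which $z$ is nonconstant. The Galois theory of the cyclic extension defined by $z\mapsto z^d$ shows that $\C\{w\}$ is the smallest ring of the form $\C\{w'\}$ containing the germs of $\cF$. So $w$ is independent of $h_0$, up to an invertible change of variable.

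Identify $x$ and $x'$ when the systems $(h^x)_{h\in\cF}$ and $(h^{x'})_{h\in\cF}$ differ by an invertible change of variable. The quotient $\Sigma$ is an open subset of the Weierstrass analytic configuration of this system of functions over the $h_0$-plane, branch points included \cite{We}. The functions $w$ are its local coordinates, and it is Hausdorff by the identity theorem. The construction depends only on $\cF$, so it is equivariant.
\end{proof}

Thus $f$ and $\nu$ descend to $\Sigma$. The surface $\Sigma$ is hyperbolic, since it carries nonconstant bounded harmonic functions. Let $\Lambda$ be the image and $\Gamma_0$ the kernel of $\Gamma\to\Aut(\Sigma)$.

\begin{lemma}\label{kernel}
The group $Z=\rho(\Gamma_0)$ is finite cyclic and central in $\rho(\Gamma)$. The group $\Lambda$ is not amenable.
\end{lemma}

\begin{proof}
The group $\Gamma_0$ fixes each $f(x)$. By Lemma \ref{cocycle}(3), $Z$ is conjugate to a group of rotations. If it were infinite it would have a unique invariant probability measure. This measure would be preserved by $\Gamma$, contrary to $(*)$. So $Z$ is finite cyclic. It is central because the rotation number is invariant under conjugation and injective on $Z$.

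The group $\Gamma_0$ also fixes each $\nu_x$, so $\Lambda$ acts on the weak-$*$ closed convex hull of these measures. By $(*)$ it has no fixed point there.
\end{proof}

\section{The classification and the rationality theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that there is an invariant probability measure. The rotation number is then a homomorphism whose kernel fixes the support of the measure pointwise. There is no finite orbit and $\Gamma$ is finitely generated, so some rotation number is irrational. By Denjoy's theorem the measure has full support and no atoms. This gives (1).

Now assume $(*)$. Then $\Gamma$ is not abelian. If $U$ is a curve it is therefore hyperbolic, and (3) holds with $Y=U$. So let $n\geq2$, and consider $\Lambda\subset\Aut(\Sigma)$.

A hyperbolic Riemann surface with nondiscrete automorphism group is a disc, a punctured disc or an annulus. In the last two cases that group is virtually abelian. A nondiscrete subgroup of $\PSL_2(\R)$ which is not dense normalizes a proper nonzero Lie subalgebra, and so is solvable. By Lemma \ref{kernel}, either $\Lambda$ is discrete, or $\Sigma=\Delta$ and $\Lambda$ is dense in $G=\Aut(\Delta)$.

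\emph{The discrete case.} The quotient $Y=\Sigma/\Lambda$ is a hyperbolic orbifold, and $p$ induces a holomorphic surjection $q:U\to Y$. The homomorphism $\Gamma\to\Lambda$ factors through $\pi_1^{\rm orb}(Y)$, and $\rho(\Gamma)/Z$ is a quotient of $\Lambda$. It remains to see that $Y$ and $q$ are algebraic.

Choose a smooth algebraic curve in $U$ on which $q$ is nonconstant. By the Schwarz lemma, a loop around one of its punctures maps to a trivial, elliptic or parabolic element $g$ of the Fuchsian group $\pi_1^{\rm orb}(Y)$. Near the puncture, $q$ lifts to $\Delta/\langle g\rangle$, which is a disc or a punctured disc. By the removable singularity theorem, $q$ extends to a map from the completed curve to the surface $\overline Y$ obtained by filling in the cusps of $Y$. The image is open and compact, so $\overline Y$ is compact and $Y$ is an orbicurve.

Some finite \'etale cover of $Y$ is a hyperbolic curve. On the corresponding cover of $U$, the map to this curve extends over a normal crossings compactification, by the big Picard theorem in several variables \cite[\S6.3]{Ko}. Hence $q$ is algebraic, and (3) holds.

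\emph{The dense case.} The elements $g\in G$ with $\nu_{gz}=\nu_z$ for all $z\in\Delta$ form a proper closed subgroup normalized by $\Lambda$. As $\Lambda$ is dense and $G$ is simple, this subgroup is trivial.

By Selberg's lemma, $\Lambda$ has a torsion-free subgroup of finite index, which is still dense. So some $\gamma\in\Gamma$ acts on $\Delta$ as a rotation of infinite order about a point $z_0$. Then $\rho(\gamma)$ preserves $\nu_{z_0}$. If its rotation number were rational, a power of it would fix the common support of the $\nu_z$ pointwise. This contradicts the previous paragraph. By Denjoy's theorem $\rho(\gamma)$ is minimal, so the $\nu_z$ have full support.

Consider the closed subgroup
\[
\widehat G=\{(g,h)\in G\times\Homeo_+(S^1):\ h_*\nu_z=\nu_{gz}\text{ for all }z\}.
\]
It contains the image of $\Gamma$. Measure length on the circle by $\nu_{z_0}$. When $g$ stays in a compact set, Harnack's inequality shows that $h$ is uniformly bi-Lipschitz. So $\widehat G\to G$ is proper, and it is onto because its image contains $\Lambda$. Its kernel is a closed group of rotations. This is not the full rotation group, since $\nu$ is nonconstant, so it is finite. Thus $\widehat G$ is a Lie group and a finite cover of $G$.

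The closure of the powers of $\gamma$ already acts transitively on $S^1$. The stabilizer of a point in $\widehat G$ therefore has dimension two. Its Lie algebra is a Borel subalgebra, which it normalizes, so it maps into a Borel subgroup of $G$. We obtain an equivariant finite covering $S^1\to\mathbb P^1(\R)$. This is (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{gv}]
By transfer, rationality can be checked on a finite cover of $U$. Case (3) of the theorem is excluded by hypothesis. In case (1), after a finite cover, the bundle is pulled back from a flat circle bundle without holonomy over a torus. Its Godbillon--Vey class vanishes by \cite{MT}.

In case (2), pass to a finite cover on which the projective representation lifts to $\mathrm{SL}_2(\R)$. It does not factor projectively through an orbicurve. By \cite[Corollary B]{LPT}, it then comes from a tautological representation of a polydisc Shimura variety. In particular its eigenvalues are algebraic, and it is quasi-unipotent at infinity.

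The rotation number of the element $\gamma$ above is now an irrational number of the form $\log\xi/2\pi i$ with $\xi$ algebraic. It is Diophantine by Baker's theorem \cite[Theorem 3.1]{Ba}. By the theorem of Herman and Yoccoz \cite{Yo}, every conjugacy of $\rho(\gamma)$ to a rotation is a $C^\infty$ diffeomorphism. So the conjugacy in (2) is smooth, and we may assume that $\rho$ takes values in $\PSL_2^{(k)}(\R)$.

On $M$, the pullback of the flat $\PSL_2(\R)$-bundle reduces to a Borel subgroup, which is contractible. In a resulting trivialization the connection form is
\[
A=\begin{pmatrix}\eta_1/2&\eta_2\\ \eta_0&-\eta_1/2\end{pmatrix},
\]
where $\eta_0$ defines the foliation. Flatness gives $d\eta_0=\eta_1\wedge\eta_0$ and $\eta_1\wedge d\eta_1=-\frac23\operatorname{tr}A^3$. Hence the Godbillon--Vey form divided by $\pi^2$ is a rational multiple of the Chern--Simons form of the adjoint flat bundle; compare \cite{BG}. Modulo $\Z$, the class of the latter form is the pullback of $\widehat c_2$ from $U$. This is torsion by \cite[\S6.1]{Re2}, or by \cite{IS2} on a cover where the monodromy at infinity is unipotent.
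\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Under $(*)$, the proof of the theorem produces a nonamenable image of $\Gamma$ in $\PSL_2(\R)$, namely $\Lambda$ or $q_*(\Gamma)$. Such a subgroup is Zariski dense. So there is an invariant measure, and the first assertion follows.

For the second, an image in the rotation group is finite because it is abelian. If there is a finite orbit, a subgroup of finite index fixes a point. It acts trivially by Thurston's stability theorem \cite{Th2}.
\end{proof}

Differentiability was not used in Corollary \ref{equality}. For actions by homeomorphisms the square of the Euler class can be positive, as it is for Nielsen's action of the fundamental group of a Kodaira fibration. We do not know whether all minimal examples with positive square arise from families of curves, or whether any of them is of class $C^1$.

\begin{thebibliography}{AMN}

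\bibitem[AMN]{AMN} M. Adachi, Y. Matsuda, H. Nozawa, \emph{Harmonic measures and rigidity for surface group actions on the circle}, arXiv:2207.08411.

\bibitem[Ba]{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge Univ. Press, 1975.

\bibitem[Bo]{Bo} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004), 45--76.

\bibitem[BG]{BG} R. Brooks, W. Goldman, \emph{The Godbillon--Vey invariant of a transversely homogeneous foliation}, Trans. Amer. Math. Soc. \textbf{286} (1984), 651--664.

\bibitem[BIW]{BIW} M. Burger, A. Iozzi, A. Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. \textbf{172} (2010), 517--566.

\bibitem[CS]{CS} J. Cheeger, J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. \textbf{1167}, Springer, 1985, 50--80.

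\bibitem[CoS]{CoS} K. Corlette, C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008), 1271--1331.

\bibitem[DP]{DP} T. Delzant, P. Py, \emph{K\"ahler groups, real hyperbolic spaces and the Cremona group}, Compos. Math. \textbf{148} (2012), 153--184.

\bibitem[DKN]{DKN} B. Deroin, V. Kleptsyn, A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. \textbf{199} (2007), 199--262.

\bibitem[Ga]{Ga} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.

\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Gr]{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem[IS1]{IS1} J. N. Iyer, C. Simpson, \emph{Regulators of canonical extensions are torsion: the smooth divisor case}, arXiv:0707.0372.

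\bibitem[IS2]{IS2} J. N. Iyer, C. Simpson, \emph{Torsion of extended Chern--Simons classes for canonical extensions of flat bundles}, arXiv:2608.20877.

\bibitem[Kb]{Kb} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. \textbf{21} (1984), 399--418.

\bibitem[Ko]{Ko} S. Kobayashi, \emph{Hyperbolic complex spaces}, Springer, 1998.

\bibitem[KS]{KS} N. Korevaar, R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. \textbf{5} (1997), 333--387.

\bibitem[LPT]{LPT} F. Loray, J. V. Pereira, F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. \textbf{3} (2016), 263--308.

\bibitem[MM]{MM} J.-F. Mattei, R. Moussu, \emph{Holonomie et int\'egrales premi\`eres}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 469--523.

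\bibitem[MT]{MT} S. Morita, T. Tsuboi, \emph{The Godbillon--Vey class of codimension one foliations without holonomy}, Topology \textbf{19} (1980), 43--49.

\bibitem[Na1]{Na1} A. Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 749--758.

\bibitem[Na2]{Na2} A. Navas, \emph{Groups of circle diffeomorphisms}, Univ. of Chicago Press, 2011.

\bibitem[Re1]{Re1} A. Reznikov, \emph{All regulators of flat bundles are torsion}, Ann. of Math. \textbf{141} (1995), 373--386.

\bibitem[Re2]{Re2} A. Reznikov, \emph{Analytic topology of groups, actions, strings and varieties}, arXiv:math/0001135.

\bibitem[Sa]{Sa} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. \textbf{49} (1986), 125--134.

\bibitem[Si]{Si} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980), 73--111.

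\bibitem[Th1]{Th1} W. Thurston, \emph{Noncobordant foliations of $S^3$}, Bull. Amer. Math. Soc. \textbf{78} (1972), 511--514.

\bibitem[Th2]{Th2} W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology \textbf{13} (1974), 347--352.

\bibitem[We]{We} H. Weyl, \emph{The concept of a Riemann surface}, Addison-Wesley, 1964.

\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ecole Norm. Sup. \textbf{17} (1984), 333--359.

\end{thebibliography}
\end{document}
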